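\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{observation}[proposition]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Spin}{Spin}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Ac}{\mathcal{A}}
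\newcommand{\Cc}{\mathcal{C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\bt}{b^{(2)}}
\newcommand{\db}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Convex cocompact actions and the Singer conjecture]{Convex cocompact actions, Anosov representations, and the Singer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$-Betti numbers of a closed properly convex real projective manifold vanish outside the middle dimension. In particular, in dimension $2k$ the Euler characteristic satisfies $(-1)^k\chi\geq 0$. More generally, if a group acts convex cocompactly on a properly convex domain in $\Pb(\Rb^d)$, then its $L^2$-Betti numbers vanish in all degrees at least $d/2$. This gives a sharp lower bound for the dimension of a projective Anosov representation.

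We also prove the Singer conjecture for closed spacelike manifolds of maximal dimension in pseudo-Riemannian hyperbolic geometry, using a Lefschetz operator on spinor-valued forms. This applies to the Gromov-Thurston branched covers of every degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of non-compact type and let $M=\Gamma\backslash X$ be a closed manifold of dimension $n$. When $n$ is even, the proportionality principle shows that $(-1)^{n/2}\chi(M)\geq0$. Behind this inequality is a stronger statement about the $L^2$-Betti numbers $\bt_k(M)$, which are the von Neumann dimensions of the spaces of square integrable harmonic forms on the universal cover.

\begin{theorem}[Borel~\cite{Bor}]\label{thm:borel}
If $M$ is a closed locally symmetric $n$-manifold of non-compact type, then $\bt_k(M)=0$ for all $k\neq n/2$.
\end{theorem}

The \emph{Singer conjecture} is the same assertion for a closed aspherical manifold. The resulting inequality $(-1)^{n/2}\chi(M)\geq0$ is the \emph{Hopf-Thurston conjecture}; see~\cite[Chapter 11]{L2002}. Beyond Theorem~\ref{thm:borel}, the classical results which hold in all dimensions require a K\"ahler metric, as in Gromov~\cite{Gro}, or strongly pinched curvature, as in Donnelly-Xavier~\cite{DX}.

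The theory of Anosov representations and convex cocompact actions supplies two other families of closed aspherical manifolds: quotients of properly convex domains, and quotients of spacelike submanifolds of pseudo-Riemannian hyperbolic space. Their holonomy groups are typically not lattices. In this paper we prove the Singer conjecture for both families.

\subsection{Convex divisible domains}

An open set $\Omega\subset\Pb(\Rb^d)$ is a \emph{properly convex domain} if it is non-empty, bounded, and convex in some affine chart. Its stabilizer in $\PGL_d(\Rb)$ is denoted by $\Aut(\Omega)$. Our first main result is the following.

\begin{theorem}\label{thm:main}(see Section~\ref{sec:proofs})
Suppose $\Omega\subset\Pb(\Rb^{n+1})$ is a properly convex domain and $\Gamma\leq\Aut(\Omega)$ is a torsion-free discrete group such that $M=\Gamma\backslash\Omega$ is compact. Then
\[
\bt_k(M)=0\quad\text{for all } k\neq n/2.
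\]
In particular, $(-1)^{n/2}\chi(M)\geq0$ when $n$ is even.
\end{theorem}

\begin{remark}\
\begin{enumerate}
\item We do not assume that $\Omega$ is strictly convex or that $\Gamma$ is irreducible.
\item Examples which are not locally symmetric were constructed by Benoist~\cite{B2006}, Kapovich~\cite{Kap}, and Blayac-Viaggi~\cite{BV}, among others. For the locally symmetric manifolds which occur, see~\cite{RSS}.
\item To our knowledge, the inequality for $\chi(M)$ is new even when $n=4$. Equality holds for tori and for cocompact lattices in $\SL_3(\Cb)$. We do not know whether it can hold when $\Omega$ is strictly convex.
\end{enumerate}
\end{remark}

\subsection{Convex cocompact actions and Anosov representations}

Theorem~\ref{thm:main} is a special case of a result about convex cocompact groups in the sense of Danciger, Gu\'eritaud, and Kassel~\cite{DGKb}.

\begin{definition}\label{defn:cc}
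A discrete group $\Gamma\leq\Aut(\Omega)$ is \emph{convex cocompact} if there is a non-empty closed convex $\Gamma$-invariant set $\Cc\subset\Omega$ such that $\Gamma\backslash\Cc$ is compact and $\overline{\Gamma z}\cap\partial\Omega\subset\overline{\Cc}$ for every $z\in\Omega$.
\end{definition}

\begin{theorem}\label{thm:cc}(see Section~\ref{sec:proofs})
Suppose $\Omega\subset\Pb(\Rb^d)$ is a properly convex domain and $\Gamma\leq\Aut(\Omega)$ is convex cocompact. Then $\bt_k(\Gamma)=0$ for all $k\geq d/2$.
\end{theorem}

Davis and Okun~\cite{DO} conjectured that the $L^2$-Betti numbers of a group acting properly on a contractible manifold vanish above half the dimension of that manifold. Theorem~\ref{thm:cc} confirms this for the action of $\Gamma$ on $\Omega$.

Zimmer~\cite{Zim} and Danciger-Gu\'eritaud-Kassel~\cite{DGKb} related convex cocompactness to projective Anosov representations, whose definition is recalled in Section~\ref{sec:prelim}. We will use the following form of this relation.

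\begin{theorem}[Zimmer~\cite{Zim}]\label{thm:zimmer}
Let $\Gamma$ be a one-ended word hyperbolic group which is not commensurable to a closed surface group. The image of any irreducible projective Anosov representation $\Gamma\to\PGL_d(\Rb)$ preserves a properly convex domain $\Omega\subset\Pb(\Rb^d)$. Moreover, $\Omega$ can be chosen so that the image acts cocompactly on a non-empty closed convex set $\Cc\subset\Omega$ for which $\overline\Cc\cap\partial\Omega$ consists of extreme points of $\Omega$.
\end{theorem}

Together with Theorem~\ref{thm:cc}, this restricts all projective Anosov representations, with no assumption of convexity or irreducibility.

\begin{theorem}\label{thm:anosov}(see Section~\ref{sec:proofs})
Suppose $\Gamma$ is a word hyperbolic group and $\bt_k(\Gamma)\neq0$ for some $k\geq2$. If there is a projective Anosov representation $\Gamma\to\PGL_d(\Rb)$, then $d\geq 2k+1$.
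\end{theorem}

\begin{remark}
Cocompact lattices in $\PO(2k,1)$ show that the bound is sharp for every $k$. By comparison, the bound of Canary and Tsouvalas~\cite{CT} on cohomological dimension gives $d\geq k+1$.
\end{remark}

\subsection{Pseudo-Riemannian hyperbolic geometry}

Let $\Rb^{n,q}$ be $\Rb^{n+q}$ with a symmetric bilinear form $\langle\cdot,\cdot\rangle$ having $n$ positive and $q$ negative directions. The set of negative lines is denoted by $\Hb^{n,q-1}$. An immersion is \emph{spacelike} if the induced metric is positive definite. Our second main result is the following.

\begin{theorem}\label{thm:spacelike}(see Section~\ref{sec:proofs})
Suppose $M$ is a closed connected $n$-manifold, $\rho:\pi_1(M)\to\OO(n,q)$ is a representation, and there is a $\rho$-equivariant smooth spacelike immersion $\wt M\to\Rb^{n,q}$. Then $\bt_k(M)=0$ for all $k\neq n/2$. In particular, $(-1)^{n/2}\chi(M)\geq0$ when $n$ is even.
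\end{theorem}

There is no restriction on $q$ and no assumption on the curvature of $M$. Through the developing map, the theorem applies to closed spacelike hypersurfaces in anti-de Sitter manifolds. It also applies to the $\Hb^{n,q-1}$-convex cocompact groups of~\cite{DGKa} whose boundary is a sphere of the largest possible dimension. These are the groups appearing in the higher-dimensional Teichm\"uller spaces of Beyrer and Kassel~\cite{BK}.

\begin{corollary}\label{cor:hpq}(see Section~\ref{sec:proofs})
Suppose $\Gamma\leq\PO(n,q)$ is $\Hb^{n,q-1}$-convex cocompact and $\partial\Gamma$ is homeomorphic to $S^{n-1}$, where $n\geq2$. Then $\bt_k(\Gamma)=0$ for all $k\neq n/2$.
\end{corollary}

Gromov and Thurston~\cite{GT} considered closed hyperbolic manifolds with a dihedral group of isometries generated by two reflections, and formed cyclic covers branched along the intersection of the mirrors. We call these \emph{Gromov-Thurston branched covers}, with the precise conventions of~\cite{MST}.

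\begin{corollary}\label{cor:GT}(see Section~\ref{sec:proofs})
The Singer conjecture holds for Gromov-Thurston branched covers of every degree.
\end{corollary}

Avramidi, Okun, and Schreve~\cite{AOS} proved the Singer conjecture for such branched covers when the degree is prime to a finite set of primes, which depends on the base and the branch locus.

\subsection{Cohomology with coefficients}

We do not estimate scalar harmonic forms on the universal cover. Instead, we find one finite dimensional representation whose cohomology vanishes in the required degrees on every finite cover, and then reduce modulo a large prime. In the convex case the representation is an exterior power. Here $\Aut(\Omega)$ is identified with the group of matrices of determinant $\pm1$ which preserve a convex cone over $\Omega$.

\begin{theorem}\label{thm:wedge}(see Section~\ref{sec:wedge})
Suppose $\Omega\subset\Pb(\Rb^d)$ is a properly convex domain and $\Gamma\leq\Aut(\Omega)$ is convex cocompact. If $1\leq j\leq d/2$ and $k\geq d-j$, then
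\[
H^k(\Gamma;\wedge^j\Rb^{d*})=0.
\]
\end{theorem}

For a closed hyperbolic manifold, the case $j=2$, $k=d-2$ is Poincar\'e dual to Calabi-Weil rigidity. In the spacelike case we use a non-zero finite dimensional complex module $S$ over the Clifford algebra of $\Rb^{n,q}$.

\begin{theorem}\label{thm:spinor}(see Section~\ref{sec:spinor})
Suppose $M$ is a closed connected $n$-manifold, $\rho:\pi_1(M)\to\Spin_0(n,q)$ is a representation, and there is a $\rho$-equivariant smooth spacelike immersion $\wt M\to\Rb^{n,q}$. Then $H^k(M;S)=0$ for all $k\neq n/2$.
\end{theorem}

\subsection{Relation to earlier work}

For lattices, vanishing theorems like the last two go back to Matsushima-Murakami and Raghunathan; see~\cite{BW}. Koszul~\cite{Kos} and Shima~\cite{Shi} proved vanishing theorems for compact Hessian manifolds. In particular, when $\Gamma\backslash\Omega$ is compact and $j<d/2$, Theorem~\ref{thm:wedge} can be deduced from Shima's version of the Kodaira-Nakano theorem. For $j=d/2$ we use an estimate of Donnelly-Fefferman~\cite{DF} in the form given by Gromov~\cite{Gro}.

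The principle that an exact Lefschetz operator concentrates cohomology in the middle degree is also Gromov's. The pointwise $\mathfrak{sl}_2$-action on spinor-valued forms was studied by Slupinski~\cite{Slu}, and on $0$-forms the operator in Lemma~\ref{lem:skew} is the Dirac operator of Witten~\cite{Wit}. The new point in Theorem~\ref{thm:spinor} is that this operator is skew-adjoint in every degree, which replaces the K\"ahler identities. Finally, the comparison between twisted and untwisted $L^2$-Betti numbers is due to Boschheidgen and Jaikin-Zapirain~\cite{BJ}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Given an orthonormal basis $e_1,\dots,e_n$ of a Euclidean space, $\iota_i$ denotes contraction of a form with $e_i$ and $\varepsilon_i=\iota_i^*$ denotes exterior multiplication by the dual covector. Thus $\varepsilon_i\iota_j+\iota_j\varepsilon_i=\delta_{ij}$. The Hessian of a function on a vector space is $D^2f$. We write $A\lesssim B$ if $A\leq CB$ for a uniform constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

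\subsection{$L^2$-Betti numbers}

The following facts can be found in~\cite[Theorems 1.35 and 6.54]{L2002}.
\begin{enumerate}
\item If $X$ is a finite aspherical complex, then $\bt_k(X)=\bt_k(\pi_1(X))$ and $\chi(X)=\sum(-1)^k\bt_k(X)$.
\item If $M$ is a closed $n$-manifold, then $\bt_k(M)=\bt_{n-k}(M)$.
\item The vanishing of $\bt_k(\Gamma)$ is unaffected by passing to a finite index subgroup or to a quotient by a finite normal subgroup.
\item For $k\geq2$, $\bt_k$ is additive under free products and vanishes for free groups and closed surface groups.
\end{enumerate}

\begin{theorem}[L\"uck~\cite{L1994}]\label{thm:luck}
Suppose $X$ is a finite connected complex and $\Gamma_1\geq\Gamma_2\geq\cdots$ are finite index normal subgroups of $\Gamma=\pi_1(X)$ with trivial intersection. Then
\[
\bt_k(X)=\lim_{i\to\infty}\frac{b_k(\Gamma_i\backslash\wt X;\Qb)}{[\Gamma:\Gamma_i]}.
\]
\end{theorem}

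We need the following variant of the main result of~\cite{BJ}. A direct proof is given in Appendix~\ref{app}.

\begin{proposition}\label{prop:untwist}
Suppose $X$ is a finite connected complex, $\pi_1(X)$ is residually finite, and $W$ is a non-zero finite dimensional real or complex representation of $\pi_1(X)$. If $H^k(X';W)=0$ for every finite cover $X'\to X$, then $\bt_k(X)=0$.
\end{proposition}

We will also use that finitely generated matrix groups over $\Cb$ are residually finite (Mal'cev) and virtually torsion-free (Selberg).

\subsection{Properly convex domains}\label{subsec:convex}

The Hilbert metric $d_\Omega$ on a properly convex domain is a proper geodesic metric, and $\Aut(\Omega)$ acts properly by isometries. The next observation follows from the cross ratio formula for $d_\Omega$.

\begin{observation}\label{obs:hilbert}
Suppose $z_i,z_i'\in\Omega$ converge to $\xi,\xi'\in\partial\Omega$. If $d_\Omega(z_i,z_i')$ is bounded, then either $\xi=\xi'$ or both points lie in an open line segment contained in $\partial\Omega$. If $d_\Omega(z_i,z_i')\to0$, then $\xi=\xi'$.
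\end{observation}

Let $\wh\Omega\subset\Rb^d$ be a convex cone over $\Omega$. Its characteristic function is $\varphi(v)=\int e^{-\ell(v)}d\ell$, where the integral is over the dual cone. This function is smooth, positive, $\Aut(\Omega)$-invariant, and homogeneous of degree $-d$, and $D^2\log\varphi$ is positive definite~\cite{Vin}. Define
\[
u_0=\varphi^{-1/d},\qquad \theta=d\log u_0,\qquad h_0=-D^2u_0/u_0 .
\]
Then $g_0:=-D^2\log u_0=h_0+\theta^2$ is positive definite. Since $u_0$ is homogeneous of degree one, at each $v\in\wh\Omega$ we have $h_0(v,\cdot)=0$ and $\theta(v)=1$. Hence $u_0$ is concave and $h_0$ descends to an invariant Riemannian metric on $\Omega$.

\subsection{Anosov representations}

A representation $\rho:\Gamma\to\PGL_d(\Rb)$ of a word hyperbolic group is \emph{projective Anosov} if the ratio of the first two singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. This condition passes to quasi-convex subgroups, and it implies that $\rho$ has finite kernel and discrete image.

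Such a representation has continuous equivariant maps $\xi:\partial\Gamma\to\Pb(\Rb^d)$ and $\eta:\partial\Gamma\to\Pb(\Rb^{d*})$ with $\xi(x)\subset\ker\eta(y)$ if and only if $x=y$. If $\gamma$ has infinite order and fixed points $\gamma^\pm$, then $\rho(\gamma)^m[v]\to\xi(\gamma^+)$ for all $v\notin\ker\eta(\gamma^-)$. Conversely, an irreducible representation which admits continuous equivariant maps with this incidence property is projective Anosov~\cite[Proposition 4.10]{GW}.

\subsection{K\"ahler identities}\label{subsec:kahler}

Suppose $\omega=i\partial\db\psi$ is a K\"ahler form on a manifold of complex dimension $d$. Let $L=\omega\wedge$ and $\Lambda=L^*$. Give the trivial line bundle the metric $e^{-a\psi}$, where $a\in\Rb$. Let $\Delta'$ and $\Delta''$ be the Laplacians of the $(1,0)$ and $(0,1)$ parts of its Chern connection. On forms of total degree $m$,
\begin{equation}\label{eq:nakano}
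[L,\Lambda]=m-d\qquad\text{and}\qquad \Delta''=\Delta'+a(m-d).
\end{equation}
When $a=0$, the operators $L$ and $\Lambda$ commute with $\Delta''$. These are local identities; see~\cite[Chapters VI and VII]{Dem}.

\section{A Lefschetz operator on spacelike manifolds}\label{sec:spinor}

This section contains the proof of Theorem~\ref{thm:spinor}. Fix $M$, $\rho$, and an equivariant spacelike immersion $x:\wt M\to\Rb^{n,q}$. We give $M$ the induced metric, identify tangent vectors with their images under $dx$, and let $\II$ be the second fundamental form. Write $c(v)$ for Clifford multiplication on $S$, with the convention $c(v)^2=\langle v,v\rangle$. Recall that $c(gv)=gc(v)g^{-1}$ for $g\in\Spin_0(n,q)$.

\subsection{A metric on the flat spinor bundle}

Fix a positive definite $n$-plane $P_0\subset\Rb^{n,q}$ and orthonormal bases of $P_0$ and $P_0^\perp$. Their images under $c$ generate a finite group. Choose a positive definite Hermitian product $h_{P_0}$ on $S$ which is invariant under this group. Then $c(v)$ is self-adjoint for $v\in P_0$ and skew-adjoint for $v\in P_0^\perp$.

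The stabilizer of $P_0$ in $\Spin_0(n,q)$ is generated, up to sign, by exponentials of products $c(v)c(w)$ with $v\perp w$ both in $P_0$ or both in $P_0^\perp$. These products are skew-adjoint, so the stabilizer preserves $h_{P_0}$. Translating by the group gives a smooth equivariant family of Hermitian products $h_P$, indexed by the positive definite $n$-planes $P$.

Taking $P$ to be the tangent space of $\wt M$ defines a metric $h$ on the flat bundle over $M$ with fiber $S$. For this metric, tangent vectors act by self-adjoint operators and normal vectors act by skew-adjoint operators. In a local orthonormal frame $e_1,\dots,e_n$, set
\[
c_i=c(e_i),\qquad B_{ij}=c\big(\II(e_i,e_j)\big),\qquad A_i=\frac12\sum_j B_{ij}c_j .
\]
The operators $B_{ij}=B_{ji}$ are skew-adjoint and anticommute with every $c_l$. Since $c_ic_j+c_jc_i=2\delta_{ij}$, it follows that
\begin{equation}\label{eq:A}
A_i^*=A_i,\qquad [A_i,c_j]=B_{ij},\qquad \sum_ic_iA_i=-\frac12\sum_iB_{ii}.
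\end{equation}
Let $\nabla^{\rm flat}$ be the flat connection, and define a new connection by $\nabla_i=\nabla^{\rm flat}_i-A_i$.

\begin{lemma}\label{lem:connection}
The connection $\nabla$ preserves $h$. Clifford multiplication by tangent vectors is parallel for $\nabla$ and the Levi-Civita connection.
\end{lemma}

\begin{proof}
Work at a point with tangent space $P$. The operator $A_i$ belongs to the Lie algebra of $\Spin_0(n,q)$, and by Equation~\eqref{eq:A} it sends the vector $e_j$ to $\II(e_i,e_j)$. So the curve $t\mapsto\exp(tA_i)P$ has the same initial velocity as the Gauss map in the direction $e_i$. Hence for flat sections $s,s'$,
\[
e_i\cdot h(s,s')=\frac{d}{dt}\Big|_{t=0}h_P\big(e^{-tA_i}s,e^{-tA_i}s'\big)=h(\nabla_is,s')+h(s,\nabla_is').
\]
This proves the first assertion. For a tangent vector field $Y$, the Gauss formula and Equation~\eqref{eq:A} give
\[
[\nabla_i,c(Y)]=c\big(\nabla^{\rm LC}_iY+\II(e_i,Y)\big)-[A_i,c(Y)]=c\big(\nabla^{\rm LC}_iY\big).\qedhere
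\]
\end{proof}

\subsection{The identities}

Extend $\nabla$ to $S$-valued forms using the Levi-Civita connection. Endomorphisms of $S$ act only on the coefficients, so they commute with $\varepsilon_i$ and $\iota_i$. The differential of the flat bundle is
\[
d=\sum_i\varepsilon_i(\nabla_i+A_i).
\]
Define
\[
L=\sum_i\varepsilon_ic_i\qquad\text{and}\qquad\Lambda=L^*=\sum_i\iota_ic_i .
\]
These operators have degrees $1$ and $-1$, and they are $\nabla$-parallel by Lemma~\ref{lem:connection}. Since $x$ is equivariant, $c(x)$ is a globally defined endomorphism of the flat bundle over $M$. The Leibniz rule gives
\begin{equation}\label{eq:exact}
L=d\circ c(x)-c(x)\circ d .
\end{equation}

\begin{lemma}\label{lem:sl2}
On $k$-forms, $\Lambda L-L\Lambda=n-2k$.
\end{lemma}

\begin{proof}
We compute
\[
\Lambda L=\sum_{i,j}(\delta_{ij}-\varepsilon_i\iota_j)c_jc_i=n-\sum_{i,j}\varepsilon_i\iota_j(2\delta_{ij}-c_ic_j)=n-2k+L\Lambda.\qedhere
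\]
\end{proof}

\begin{lemma}\label{lem:skew}
The operator $d\Lambda+\Lambda d$ is formally skew-adjoint. That is,
\[
d\Lambda+\Lambda d=-(d^*L+Ld^*).
\]
\end{lemma}

\begin{proof}
Since $\Lambda$ is parallel,
\begin{align*}
d\Lambda+\Lambda d&=\sum_{i,j}(\varepsilon_i\iota_j+\iota_j\varepsilon_i)c_j\nabla_i+\sum_{i,j}\big(\varepsilon_i\iota_jA_ic_j+\iota_j\varepsilon_ic_jA_i\big)\\
&=\sum_ic_i\nabla_i+\sum_{i,j}\varepsilon_i\iota_j[A_i,c_j]+\sum_ic_iA_i\\
&=\sum_ic_i\nabla_i+\sum_{i,j}\varepsilon_i\iota_jB_{ij}-\frac12\sum_iB_{ii}.
\end{align*}
The first term is formally skew-adjoint by Lemma~\ref{lem:connection}, because each $c_i$ is self-adjoint. The other two terms are skew-adjoint because $(\varepsilon_i\iota_j)^*=\varepsilon_j\iota_i$ and $B_{ij}^*=-B_{ji}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:spinor}}

By the Hodge theorem, every class in $H^k(M;S)$ is represented by a smooth form $\alpha$ with $d\alpha=0$ and $d^*\alpha=0$. Lemma~\ref{lem:skew} gives $d\Lambda\alpha=-d^*L\alpha$. The images of $d$ and $d^*$ are orthogonal, so
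\[
d\Lambda\alpha=0\qquad\text{and}\qquad d^*L\alpha=0 .
\]
On the other hand, Equation~\eqref{eq:exact} and its adjoint give
\[
L\alpha=d\big(c(x)\alpha\big)\qquad\text{and}\qquad\Lambda\alpha=-d^*\big(c(x)^*\alpha\big).
\]
Thus $L\alpha$ is exact and coclosed, while $\Lambda\alpha$ is coexact and closed. So both vanish. Lemma~\ref{lem:sl2} now implies that $(n-2k)\alpha=0$. \qed

\section{Constructing a complete Hessian metric}\label{sec:metric}

In this section and the next, $\Omega\subset\Pb(\Rb^d)$, $\Gamma$, and $\Cc$ are as in Definition~\ref{defn:cc}. The group $\Gamma$ is finitely generated, since it acts properly and cocompactly on $\Cc$. Convex cocompactness passes to finite index subgroups, and restriction to such a subgroup is injective on cohomology with coefficients in a real representation. So in proving Theorem~\ref{thm:wedge} we may assume that $\Gamma$ is a torsion-free subgroup of $\SL_d(\Rb)$ preserving $\wh\Omega$.

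\subsection{A concave defining function}

Fix a linear functional $\ell_0$ which is positive on the closure of $\wh\Omega$, except at the origin. We identify $\overline\Omega$ with the slice $\ell_0=1$ of this closure.

\begin{lemma}\label{lem:finite}
Suppose $\ell\in\Rb^{d*}$ is negative on $\overline\Cc$ and $K\subset\Omega$ is compact. Then $\ell<0$ on $\gamma K$ for all but finitely many $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
Otherwise there are distinct $\gamma_i\in\Gamma$ and points $z_i\in K$ with $\ell(\gamma_iz_i)\geq0$. After passing to a subsequence, $z_i\to z\in K$ and $\gamma_iz\to\xi\in\partial\Omega$. Then $\xi\in\overline\Cc$ by Definition~\ref{defn:cc}, and $\gamma_iz_i\to\xi$ by Observation~\ref{obs:hilbert}. Hence $\ell(\xi)\geq0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:u}
There is a smooth $\Gamma$-invariant function $u:\wh\Omega\to\Rb$, homogeneous of degree one, with the following properties:
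\begin{enumerate}
\item $u_0-u$ is non-negative and convex, and it vanishes on $\Cc$,
\item $\overline M:=\Gamma\backslash\{z\in\Omega:u(z)\geq0\}$ is a compact aspherical manifold with fundamental group $\Gamma$, whose (possibly empty) boundary is given by $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compact set $K$, possibly empty, with
\[
\Gamma K=\{z\in\Omega:d_\Omega(z,\Cc)=1\}.
\]
Each point of $K$ can be strictly separated from the compact convex set $\overline\Cc$. So there are functionals $\ell_1,\dots,\ell_r$, negative on $\overline\Cc$, such that $\max_i\ell_i>0$ on $K$. Let $\phi:\Rb\to\Rb$ be a smooth convex function which is zero on $(-\infty,0]$ and positive on $(0,\infty)$. For $v\in\wh\Omega$ define
\[
f(v)=\sum_{\gamma\in\Gamma}\sum_{i=1}^r\ell_0(\gamma v)\,\phi\left(\frac{\ell_i(\gamma v)}{\ell_0(\gamma v)}\right).
\]
The sum is locally finite by Lemma~\ref{lem:finite}. Each term is convex, since $(s,t)\mapsto t\phi(s/t)$ is convex for $t>0$. Thus $f$ is smooth, convex, non-negative, invariant, and homogeneous of degree one. It vanishes on $\Cc$ and is positive on $K$.

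Let $u=u_0-tf$, where $t>0$ is so large that $u<0$ on $K$. Then $u$ is concave, so $\{u\geq0\}$ is convex. This set contains $\Cc$ and misses $\Gamma K$. Hence it lies in the $1$-neighborhood of $\Cc$ and has compact quotient. Finally, a concave function which is positive somewhere has no critical points on its zero set.
\end{proof}

\subsection{The metric}

Let $M$ be the interior of $\overline M$, let $U=\{u>0\}\subset\wh\Omega$, and let
\[
N=(\Gamma\times2^{\Zb})\backslash U,
\]
where $2^{\Zb}$ acts by scalar multiplication. The map $v\mapsto([v],\log u_0(v))$ identifies $N$ with $M\times S^1$. Under this identification $\theta$ is the length form of the circle.

The ratio $\delta=u/u_0$ descends to a smooth function $\overline M\to[0,1]$ which vanishes exactly on the boundary. On $U$ define
\[
\psi=-\frac12\log(uu_0)\qquad\text{and}\qquad g=D^2\psi .
\]
The function $\psi$ is $\Gamma$-invariant and $\psi(2v)=\psi(v)-\log2$. So $d\psi$ and $g$ descend to $N$.

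\begin{lemma}\label{lem:metric}
The tensor $g$ is a complete Riemannian metric on $N$. Moreover:
\begin{enumerate}
\item $|d\psi|_g$ and $|\theta|_g$ are bounded,
\item $|\zeta|_g^2\lesssim\delta\,|\zeta|^2_{g_0}$ for each covector $\zeta$ at $v\in U$ with $\zeta(v)=0$,
\item $\det g\lesssim\delta^{-d}\det g_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tensor $h_1=-D^2u/u_0$ annihilates the radial direction and satisfies $h_1\geq h_0$. So it descends to a Riemannian metric on $\overline M$, and $h_1\asymp h_0$ by compactness. Since $d\log u=\theta+d\delta/\delta$,
\begin{equation}\label{eq:g}
2g=h_0+\theta^2+\frac{h_1}{\delta}+\left(\theta+\frac{d\delta}{\delta}\right)^2\asymp\theta^2+\frac{h_0}{\delta}+\left(\frac{d\delta}{\delta}\right)^2 .
\end{equation}
Thus $g$ is positive definite, and the proper function $-\log\delta$ on $N$ has bounded gradient. Hence $g$ is complete.

Parts (1) and (2) follow from Equation~\eqref{eq:g} and the formula $d\psi=-\theta-d\delta/(2\delta)$. The determinant of the right hand side of Equation~\eqref{eq:g} relative to $g_0$ is
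\[
\delta^{-(d-1)}\big(1+|d\delta|_{h_0}^2/\delta\big),
\]
which gives (3).
\end{proof}

\section{The cohomology of convex cocompact groups}\label{sec:wedge}

We now prove Theorem~\ref{thm:wedge}, keeping the notation of Section~\ref{sec:metric}. Fix $1\leq j\leq d/2$ and $k\geq d-j$, and set
\[
W=\wedge^j\Rb^{d*}\qquad\text{and}\qquad a=d-2j\geq0 .
\]
We first show that square integrable closed $W$-valued $(k+1)$-forms on $N$ are exact. We then produce such a form from each class in $H^k(\Gamma;W)$.

\subsection{An estimate on the tube domain}

Let $T=U+i\Rb^d\subset\Cb^d$, with coordinates $z=x+iy$. We regard $\psi$ as a function on $T$ which is independent of $y$. Then $\omega=i\partial\db\psi$ is a K\"ahler form. Its metric is a constant multiple of $g\oplus g$, and its volume form is a constant multiple of $\det g\,dx\,dy$. In this section $L$, $\Lambda$, $\Delta'$, $\Delta''$, and all formal adjoints refer to $\omega$ and the weight $e^{-a\psi}$, as in Section~\ref{subsec:kahler}.

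Let $\mu(z)=2z$. Define $\Ac^{r,s}$ to be the space of smooth $(r,s)$-forms $\alpha$ on $T$ which are invariant under $\Gamma$ and under translations by $i\Rb^d$, and which satisfy
\[
\mu^*\alpha=2^j\alpha .
\]
These are the sections of a vector bundle over $N$. The transformations just listed preserve $\omega$ and change $\psi$ by constants. Hence the operators of Section~\ref{subsec:kahler} preserve $\bigoplus\Ac^{r,s}$.

For $\alpha\in\Ac^{r,s}$, the density $|\alpha|^2e^{-a\psi}\det g\,dx$ on $U$ is $\Gamma$-invariant. The map $\mu$ multiplies it by $2^{2j}2^a2^{-d}=1$. So we can define
\[
\norm{\alpha}^2=\int_N|\alpha|^2e^{-a\psi}\det g\,dx .
\]
Operators which are formally adjoint on $T$ remain formally adjoint for this inner product. Indeed, by a partition of unity it suffices to check this for sections supported in a small ball in $N$. Such a ball lifts to a ball $O\subset U$, and we can integrate by parts on $O+i(\Rb^d/\Zb^d)$.

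\begin{lemma}\label{lem:estimate}
If $\alpha\in\Ac^{j,k+1}$ has compact support in $N$, then
\[
\norm{\alpha}^2\lesssim E(\alpha):=\|\db\alpha\|^2+\|\db^*\alpha\|^2 .
\]
\end{lemma}

\begin{proof}
The total degree of $\alpha$ is $j+k+1\geq d+1$. If $a>0$, then Equation~\eqref{eq:nakano} gives $E(\alpha)=(\Delta''\alpha,\alpha)\geq a\norm{\alpha}^2$.

Suppose $a=0$. We follow Gromov~\cite{Gro}. The self-adjoint operator $L\Lambda$ has constant eigenvalues and commutes with $\Delta''$. In the degree of $\alpha$, these eigenvalues are at least one by Equation~\eqref{eq:nakano}. The eigenspaces are orthogonal for both $\norm{\cdot}^2$ and $E$, so we may assume that $L\Lambda\alpha=\lambda\alpha$ with $\lambda\geq1$. Then $\alpha'=\lambda^{-1}\Lambda\alpha$ satisfies
\[
L\alpha'=\alpha,\qquad\norm{\alpha'}^2=\lambda^{-1}\norm{\alpha}^2,\qquad E(\alpha')=\lambda^{-1}E(\alpha).
\]
Let $\kappa$ be exterior multiplication by $-i\partial\psi$. This operator preserves $\bigoplus\Ac^{r,s}$, is bounded by Lemma~\ref{lem:metric}, and satisfies $L=\db\kappa+\kappa\db$. Therefore
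\[
\norm{\alpha}^2=(\db^*\alpha,\kappa\alpha')+(\alpha,\kappa\db\alpha')\leq2\norm{\kappa}\norm{\alpha}E(\alpha)^{1/2}.\qedhere
\]
\end{proof}

View $W$ as a flat bundle over $N=M\times S^1$ which is pulled back from $M$. The correspondence
\[
\sum\alpha_{IJ}(x)\,d\bar z^J\wedge dz^I\ \longleftrightarrow\ \sum\alpha_{IJ}(x)\,dx^J\otimes dx^I
\]
identifies $\Ac^{j,s}$ with the space of $s$-forms on $N$ with values in $W\otimes\Cb$. Here the factor $2^j$ in the definition of $\Ac^{j,s}$ is accounted for by $\mu^*dz^I=2^jdz^I$. The operator $2\db$ corresponds to the differential of the flat bundle.

\begin{lemma}\label{lem:exact}
If $\alpha$ is a smooth closed $W$-valued $(k+1)$-form on $N$ and $\norm{\alpha}<\infty$, then $\alpha$ is exact.
\end{lemma}

\begin{proof}
Since $(N,g)$ is complete, it has an exhausting sequence of cut-off functions whose gradients tend uniformly to zero. So compactly supported smooth forms are dense in $\operatorname{Dom}\db\cap\operatorname{Dom}\db^*$ for the graph norm, as in~\cite[Chapter VIII, Section 3]{Dem}. Hence Lemma~\ref{lem:estimate} holds on this domain.

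The standard Hilbert space argument~\cite[Chapter VIII, Section 1]{Dem} then gives a square integrable solution of $\db\sigma=\alpha$ in the sense of distributions. Smooth forms and currents compute the same cohomology of a flat bundle, so $\alpha$ is exact.
\end{proof}

\subsection{Choosing a representative}

A general $W$-valued form on $\overline M$ need not give a square integrable form on $N$. We correct this by an exact form. Let $F^j$ be the subbundle of $W$ whose fiber at $[v]$ is $\wedge^j(v^\perp)$, where $v^\perp\subset\Rb^{d*}$ is the annihilator of $v$.

\begin{lemma}\label{lem:rep}
Every class in $H^k(\overline M;W)$ is represented by a closed form which is smooth on $\overline M$ and takes values in $F^j$.
\end{lemma}

\begin{proof}
Represent each point of $\Omega$ by the vector $v\in\wh\Omega$ with $u_0(v)=1$. This choice is equivariant. Contraction of the coefficients with $v$ gives a bundle map $\iota_v:W\to F^{j-1}$ with kernel $F^j$. Further, $dv$ identifies the tangent space of $\overline M$ with $\Rb^d/\Rb v$, and hence identifies $F^j$ with $\wedge^jT^*\overline M$.

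Suppose $\sigma$ is a $(k-1)$-form with values in $F^j$. Differentiating the equation $\iota_v\sigma=0$ gives $\iota_vd\sigma=-R\sigma$, where
\[
R=\sum_i\varepsilon_i\otimes\iota_i:\ \wedge^{k-1}T^*\overline M\otimes\wedge^jT^*\overline M\longrightarrow\wedge^kT^*\overline M\otimes\wedge^{j-1}T^*\overline M
\]
in an $h_0$-orthonormal frame. Defining $R$ by this formula in all bidegrees, we have
\[
RR^*-R^*R=\sum_i\big(\varepsilon_i\iota_i\otimes1-1\otimes\varepsilon_i\iota_i\big).
\]
In bidegree $(k,j-1)$ this equals $k-j+1$, which is positive since $k\geq d-j\geq j$. So $RR^*$ is invertible in that bidegree.

Given a smooth closed $W$-valued $k$-form $\beta$ on $\overline M$, set $\sigma=R^*(RR^*)^{-1}\iota_v\beta$. Then $\iota_v(\beta+d\sigma)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wedge}}

Represent a class in $H^k(\Gamma;W)=H^k(\overline M;W)$ by a form $\beta$ as in Lemma~\ref{lem:rep}. Then $\alpha=\theta\wedge\beta$ is a closed $W$-valued $(k+1)$-form on $N$.

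At $v\in U$, the form $\beta$ lies in $\wedge^k(v^\perp)\otimes\wedge^j(v^\perp)$. Since $e^{-a\psi}=u_0^a\delta^{a/2}$, Lemma~\ref{lem:metric} gives
\[
|\alpha|_g^2\,e^{-a\psi}\det g\,dx\ \lesssim\ \delta^{\,j+k-d+a/2}\,\Big(|\alpha|^2_{g_0}\,u_0^a\det g_0\,dx\Big).
\]
The exponent of $\delta$ is non-negative. The expression in parentheses is a continuous density on the compact manifold $\overline M\times S^1$. Hence $\norm{\alpha}<\infty$, and $\alpha$ is exact by Lemma~\ref{lem:exact}.

Since $\theta$ generates $H^1(S^1;\Rb)$, the K\"unneth formula shows that $\beta$ is exact on $M$. The inclusion $M\subset\overline M$ is a homotopy equivalence, so the class of $\beta$ is zero. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proofs of Theorems~\ref{thm:cc} and~\ref{thm:main}}

For Theorem~\ref{thm:cc} we may assume that $d\geq2$ and that $\Gamma$ is a torsion-free subgroup of $\SL_d(\Rb)$. Then $\Gamma$ is residually finite, and it has a finite classifying complex by Lemma~\ref{lem:u}.

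Let $j=\lfloor d/2\rfloor$. Every integer $k\geq d/2$ satisfies $k\geq d-j$. So Theorem~\ref{thm:wedge} gives $H^k(\Gamma';\wedge^j\Rb^{d*})=0$ for every finite index subgroup $\Gamma'\leq\Gamma$. By Proposition~\ref{prop:untwist}, $\bt_k(\Gamma)=0$. This proves Theorem~\ref{thm:cc}.

In the setting of Theorem~\ref{thm:main}, the group $\Gamma$ is convex cocompact with $\Cc=\Omega$ and $d=n+1$. Hence $\bt_k(M)=0$ for $k>n/2$, and Poincar\'e duality gives the same for $k<n/2$. When $n$ is even, it follows that $(-1)^{n/2}\chi(M)=\bt_{n/2}(M)\geq0$. \qed

\subsection{Proof of Theorem~\ref{thm:anosov}}

Replacing $\Gamma$ by a finite index subgroup of its image, we may assume that $\Gamma$ is torsion-free. By the theorems of Grushko and Stallings, $\Gamma$ is then a free product of a free group and finitely many one-ended groups. Since $k\geq2$, one of the one-ended factors has $\bt_k\neq0$, and this factor is not commensurable to a surface group. Free factors are quasi-convex, so we may replace $\Gamma$ by this factor.

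Next we reduce to the irreducible case. Let $\xi,\eta$ be the boundary maps, let $V\subset\Rb^d$ be the span of $\xi(\partial\Gamma)$, and let
\[
V_0=V\cap\bigcap_{y\in\partial\Gamma}\ker\eta(y).
\]
Suppose $V'\subset V$ is an invariant subspace which is not contained in $V_0$. Repelling fixed points are dense in $\partial\Gamma$, so $V'\not\subset\ker\eta(\gamma^-)$ for some $\gamma\neq1$. Applying powers of $\gamma$ gives $\xi(\gamma^+)\subset V'$. Since $\Gamma$ acts minimally on $\partial\Gamma$, we get $V'=V$.

Thus the representation on $V/V_0$ is irreducible. The maps $\xi$ and $\eta$ induce continuous equivariant maps for this representation with the same incidence property. So it is projective Anosov, and in particular faithful.

Let $\Cc\subset\Omega\subset\Pb(V/V_0)$ be given by Theorem~\ref{thm:zimmer}. Every orbit in $\Omega$ stays a bounded distance from $\Cc$, and $\overline\Cc\cap\partial\Omega$ consists of extreme points. By Observation~\ref{obs:hilbert}, the accumulation points of every orbit therefore lie in $\overline\Cc$. So $\Gamma$ is convex cocompact in the sense of Definition~\ref{defn:cc}. Theorem~\ref{thm:cc} now gives $2k<\dim V/V_0\leq d$. \qed

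\subsection{Proof of Theorem~\ref{thm:spacelike}}

Let $x:\wt M\to\Rb^{n,q}$ be the immersion. The induced metric is complete because $M$ is closed. The composition of $x$ with the orthogonal projection to a positive definite $n$-plane does not decrease the lengths of tangent vectors. So this composition is a covering map, and hence a diffeomorphism. It follows that $M$ is aspherical and $x$ is injective. Therefore $\rho$ is faithful and $\pi_1(M)$ is residually finite.

After passing to a finite cover, the image of $\rho$ lies in $\SO_0(n,q)$. Its preimage in $\Spin_0(n,q)$ is a finitely generated matrix group, so it has a finite index subgroup which does not contain $-1$. Hence, after passing to a further finite cover, $\rho$ lifts to $\Spin_0(n,q)$.

Theorem~\ref{thm:spinor} now applies to every finite cover of $M$. By Proposition~\ref{prop:untwist}, $\bt_k(M)=0$ for $k\neq n/2$. \qed

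\subsection{Proofs of Corollaries~\ref{cor:hpq} and~\ref{cor:GT}}

For Corollary~\ref{cor:hpq} we may assume that $\Gamma$ is torsion-free. Seppi, Smith, and Toulisse~\cite{SST} proved that such a group acts properly and cocompactly on a smooth complete spacelike submanifold of $\Hb^{n,q-1}$ diffeomorphic to $\Rb^n$. This submanifold is simply connected, so it lifts to the quadric $\langle v,v\rangle=-1$. Each element of $\Gamma$ has a unique lift to $\OO(n,q)$ preserving the lifted submanifold. Thus Theorem~\ref{thm:spacelike} applies.

For Corollary~\ref{cor:GT}, a branched cover $M$ of degree at least two has cone angle greater than $2\pi$. Monclair, Schlenker, and Tholozan~\cite{MST} proved that such an $M$ is homeomorphic to a Cauchy hypersurface in a globally hyperbolic anti-de Sitter manifold. By~\cite{BS}, this manifold contains a smooth spacelike Cauchy hypersurface $M'$, which is homeomorphic to $M$. The developing map gives an equivariant spacelike immersion of the universal cover of $M'$ into $\Rb^{n,2}$, where $n=\dim M$. Again Theorem~\ref{thm:spacelike} applies. \qed

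\appendix

\section{Removing the coefficients}\label{app}

Here we prove Proposition~\ref{prop:untwist}. The idea of making the representation virtually trivial by reducing it modulo a large prime is taken from~\cite{BJ}.

Let $\Gamma=\pi_1(X)$. The representation is defined over a finitely generated field, which is a finite extension of some $\Qb(t_1,\dots,t_s)$ with $s\geq0$. Restriction of scalars does not affect the vanishing of cohomology. So we may assume that $W$ is given by a homomorphism
\[
\tau:\Gamma\to\GL_w\big(\Zb[t_1,\dots,t_s][1/f]\big),
\]
where $f$ is a non-zero integer polynomial.

Suppose $\Gamma'\leq\Gamma$ is a normal subgroup of finite index $D$, and let $X'=\Gamma'\backslash\wt X$. The differentials of the cellular cochain complex $C^*(X';W)$ are obtained from fixed matrices over $\Zb\Gamma$ by substituting $\tau(\gamma)\otimes\pi(\gamma)$ for $\gamma$. Here $\pi$ is the permutation representation on $\Gamma/\Gamma'$.

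Let $Q$ be the block diagonal matrix formed by the differentials into and out of degree $k$, multiplied by a fixed power of $f$ so that its entries are integer polynomials. There is a constant $B$, independent of $\Gamma'$, such that:
\begin{enumerate}
\item $Q$ has at most $BD$ rows,
\item each entry of $Q$ has degree at most $B$,
\item in each row, the absolute values of all the coefficients sum to at most $B$.
\end{enumerate}
Under any specialization to a field in which $f\neq0$, the dimension of $H^k$ is $\dim C^k-\operatorname{rank}Q$. By hypothesis, this number is zero over $\Qb(t_1,\dots,t_s)$.

We will use the following consequence of the Smith normal form. If the rank of a non-singular square matrix over a principal ideal domain drops by $r$ modulo a prime, then the $r$-th power of that prime divides the determinant.

Fix an integer $m\geq1$. Choose sets $I_1,\dots,I_s\subset\Zb$, each with $m$ elements, such that $f$ has no zeros on $I=I_1\times\cdots\times I_s$. A suitable translate of $\{1,\dots,m\}^s$ has this property. By (2) and (3), there is $B'\geq2$, independent of $\Gamma'$, which bounds the $\ell^1$-norms of the rows of $Q(b)$ for all $b\in I$. Choose a prime $p\geq(B')^m$ which divides none of the integers $f(b)$.

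For $b\in I$, let $\tau_b:\Gamma\to\GL_w(\Fb_p)$ be the reduction of $\tau$ at $b$. Assume from now on that $\Gamma'$ is contained in the finite index subgroup $\bigcap_{b\in I}\ker\tau_b$.

We specialize the variables one at a time. At the $i$-th step, take a non-singular square submatrix of maximal size. Its determinant has degree at most $B^2D$ in $t_i$, so it vanishes to order at most $B^2D/m$ at some $b_i\in I_i$. Setting $t_i=b_i$ therefore lowers the rank by at most $B^2D/m$.

After $s$ steps we obtain an integer matrix $Q(b)$. Its minors have absolute value at most $(B')^{BD}$. So reduction modulo $p$ lowers its rank by at most $BD/m$. Since $\tau_b$ is trivial on $\Gamma'$, we conclude that
\[
w\,b_k(X';\Qb)\leq w\,b_k(X';\Fb_p)=\dim_{\Fb_p}H^k(X';\tau_b)\leq\frac{(sB^2+B)D}{m}.
\]
Since $\Gamma$ is residually finite, there is a nested sequence of such subgroups $\Gamma'$ with trivial intersection. Theorem~\ref{thm:luck} then gives $\bt_k(X)\leq(sB^2+B)/m$. As $m$ was arbitrary, $\bt_k(X)=0$. \qed

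\begin{thebibliography}{99}

\bibitem{AOS} G.~Avramidi, B.~Okun, and K.~Schreve. $L^2$-Betti numbers of branched covers of hyperbolic manifolds. Preprint.

\bibitem{B2006} Y.~Benoist. Convexes divisibles. IV. Structure du bord en dimension 3. \emph{Invent. Math.}, 164:249--278, 2006.

\bibitem{BS} A.~N. Bernal and M.~S\'anchez. On smooth Cauchy hypersurfaces and Geroch's splitting theorem. \emph{Comm. Math. Phys.}, 243:461--470, 2003.

\bibitem{BK} J.~Beyrer and F.~Kassel. $\Hb^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces. arXiv:2305.15031.

\bibitem{BV} P.-L. Blayac and G.~Viaggi. Divisible convex sets with properly embedded cones. arXiv:2302.07177.

\bibitem{Bor} A.~Borel. The $L^2$-cohomology of negatively curved Riemannian symmetric spaces. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.}, 10:95--105, 1985.

\bibitem{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Amer. Math. Soc., second edition, 2000.

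\bibitem{BJ} J.~Boschheidgen and A.~Jaikin-Zapirain. Twisted $L^2$-Betti numbers of sofic groups. arXiv:2201.03268.

\bibitem{CT} R.~Canary and K.~Tsouvalas. Topological restrictions on Anosov representations. \emph{J. Topol.}, 13:1497--1520, 2020.

\bibitem{DGKa} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel. Convex cocompactness in pseudo-Riemannian hyperbolic spaces. \emph{Geom. Dedicata}, 192:87--126, 2018.

\bibitem{DGKb} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel. Convex cocompact actions in real projective geometry. arXiv:1704.08711.

\bibitem{DO} M.~W. Davis and B.~Okun. Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups. \emph{Geom. Topol.}, 5:7--74, 2001.

\bibitem{Dem} J.-P. Demailly. \emph{Complex analytic and differential geometry}. Institut Fourier, 2012.

\bibitem{DF} H.~Donnelly and C.~Fefferman. $L^2$-cohomology and index theorem for the Bergman metric. \emph{Ann. of Math. (2)}, 118:593--618, 1983.

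\bibitem{DX} H.~Donnelly and F.~Xavier. On the differential form spectrum of negatively curved Riemannian manifolds. \emph{Amer. J. Math.}, 106:169--185, 1984.

\bibitem{Gro} M.~Gromov. K\"ahler hyperbolicity and $L_2$-Hodge theory. \emph{J. Differential Geom.}, 33:263--292, 1991.

\bibitem{GT} M.~Gromov and W.~Thurston. Pinching constants for hyperbolic manifolds. \emph{Invent. Math.}, 89:1--12, 1987.

\bibitem{GW} O.~Guichard and A.~Wienhard. Anosov representations: domains of discontinuity and applications. \emph{Invent. Math.}, 190:357--438, 2012.

\bibitem{Kap} M.~Kapovich. Convex projective structures on Gromov-Thurston manifolds. \emph{Geom. Topol.}, 11:1777--1830, 2007.

\bibitem{Kos} J.-L. Koszul. D\'eformations de connexions localement plates. \emph{Ann. Inst. Fourier}, 18:103--114, 1968.

\bibitem{L1994} W.~L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. \emph{Geom. Funct. Anal.}, 4:455--481, 1994.

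\bibitem{L2002} W.~L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem{MST} D.~Monclair, J.-M. Schlenker, and N.~Tholozan. Gromov-Thurston manifolds and anti-de Sitter geometry. arXiv:2310.12003.

\bibitem{RSS} S.~Riolo, A.~Seppi, and L.~Slavich. Convex projective manifolds, symmetric spaces and geometric decompositions. arXiv:2607.05662.

\bibitem{SST} A.~Seppi, G.~Smith, and J.~Toulisse. On complete maximal submanifolds in pseudo-hyperbolic space. arXiv:2305.15103.

\bibitem{Shi} H.~Shima. Vanishing theorems for compact Hessian manifolds. \emph{Ann. Inst. Fourier}, 36:183--205, 1986.

\bibitem{Slu} M.~J. Slupinski. A Hodge type decomposition for spinor valued forms. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 29:23--48, 1996.

\bibitem{Vin} \`E.~B. Vinberg. The theory of convex homogeneous cones. \emph{Trans. Moscow Math. Soc.}, 12:340--403, 1963.

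\bibitem{Wit} E.~Witten. A new proof of the positive energy theorem. \emph{Comm. Math. Phys.}, 80:381--402, 1981.

\bibitem{Zim} A.~Zimmer. Projective Anosov representations, convex cocompact actions, and rigidity. \emph{J. Differential Geom.}, 119:513--586, 2021.

\end{thebibliography}

\end{document}
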